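\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\UE}{\mathcal{UE}}
\newcommand{\COB}{\mathcal{COB}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RQ}{\mathcal{R}}
\newcommand{\ZZ}{{\sf Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dc}{d_{\mathcal C}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ch}{\operatorname{Ch}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem*{lemd}{Lemma D}
\newtheorem*{question}{Question}

\begin{document}

\title{Hyperbolic points at infinity in Teichm\"uller space}
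\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every hyperbolic group whose boundary has dimension at most $k\ge1$ embeds quasi-isometrically in the Teichm\"uller space of any surface of genus at least $2k+1$, with thick quasiconvex image. We also show that the hyperbolic points of the Thurston boundary of $\T(S_{g,p})$, which are the uniquely ergodic foliations, form a $(3g-5+p)$-connected set. For punctured spheres this set is a N\"obeling space.
\end{abstract}

\maketitle

\section{Introduction}

A boundary at infinity is most useful where it resembles the boundary of a negatively curved space, and most boundaries do so only in part. Karlsson's theory of \emph{stars} \cite{Kar} locates that part using distance alone. The star of a boundary point collects the points that halfspaces fail to separate from it, and a point whose star is a singleton is called \emph{hyperbolic}.

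Let $S=S_{g,p}$ be an orientable surface of genus $g$ with $p$ punctures, and assume throughout that
\[
n:=3g-4+p\ge 1 .
\]
The Teichm\"uller space $\T(S)$, with the Teichm\"uller metric, is compactified by Thurston's sphere $\PMF$ of dimension $2n+1$. Duchin and Fisher \cite{DF} proved that the star of a foliation $F$ contains its zero set $\ZZ(F)=\{G: i(F,G)=0\}$. Together with a result of Karlsson, this identifies the hyperbolic points with the set $\UE$ of uniquely ergodic foliations. Jyothis and Tao \cite{JT} have since computed all the stars, and shown that they can be larger than zero sets, contrary to Karlsson's conjecture.

So we know which points are hyperbolic. This paper asks how much hyperbolic geometry they carry. The complement of $\UE$ contains the zero sets of the simple closed curves, a dense family of discs of codimension one, so it is not even obvious that $\UE$ contains an arc. Which hyperbolic spaces fit inside $\T(S)$ with boundary in $\UE$? What is the shape of $\UE$ itself? The main result on the first question has been the following.

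\begin{theorem*}[Leininger--Schleimer, \cite{LS}]
For each $m$ there is a surface $S$ and an almost isometric embedding $\HH^m\to\T(S)$ with thick, quasiconvex image.
\end{theorem*}

Their surfaces come from towers of branched covers, so the genus is at least exponential in $m$. By the theorem of Bonk and Schramm \cite{BS}, each hyperbolic group then embeds quasi-isometrically in some $\T(S)$, but the surface obtained grows with the conformal dimension of the boundary. That dimension is unbounded even among groups with one-dimensional boundary \cite{Bou}. We show that only the topological dimension matters, and that it costs a linear amount of genus.

\begin{thma}[Teichm\"uller space is universal]
Let $k\ge1$ and $g\ge 2k+1$. Every hyperbolic group $G$ with $\dim\partial G\le k$ has a quasi-isometric embedding into $\Mod(S)$ whose compositions with the orbit maps to $\T(S)$ and to the curve graph $\CC(S)$ are quasi-isometric embeddings. The image in $\T(S)$ is thick and quasiconvex, and its limit set is a copy of $\partial G$ consisting of hyperbolic points.
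\end{thma}

For example, $\HH^m$ embeds as soon as $g\ge 2m-1$, and the Teichm\"uller space of genus three contains every hyperbolic group with one-dimensional boundary. For closed surfaces the linear rate is optimal, because the conclusion forces $\dim\partial G\le 4g-4$ (Theorem~\ref{gabai} below). We do not claim that the constant $2$ is optimal, and the embeddings are not homomorphisms.

For the second question, let $\COB\subset\UE$ be the set of \emph{cobounded} foliations, those whose Teichm\"uller rays stay in a thick part. Chaika and Hensel \cite{CH} proved that $\UE$ and $\COB$ are path connected and locally path connected if $g\ge5$, or if $g\ge2$ and $p\ge1$. We obtain higher connectivity, in a range that grows like half the dimension of $\PMF$.

\begin{thmb}[Hyperbolic points are highly connected]
The subsets $\UE$ and $\COB$ of $\PMF$ are $(n-1)$-connected and locally $(n-1)$-connected.
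\end{thmb}

The N\"obeling space $N_n$ is the set of points of $\R^{2n+1}$ with at most $n$ rational coordinates. It is not $n$-connected, so the next result shows that Theorem B is sharp in genus zero.

\begin{corc}
For the sphere with $n+4$ punctures, $\UE$ is homeomorphic to $N_n$.
\end{corc}

Gabai \cite{Gab} proved the corresponding statements for the larger space $\EL$ of ending laminations, and we build on his work. In Section~\ref{sec:around} we show that $\EL$ stays $(n-1)$-connected when a point is deleted. This uses a version of Gabai's method of markers, for which we give a complete proof. Compactness then yields our main tool, Lemma D: any $n$-dimensional complex in $\Mod(S)$ can be pushed outward in the curve graph by a bounded motion, in a way that can be repeated forever. The idea of pushing outward comes from Bestvina and Mess \cite{BM}, and Wright \cite{Wri} used it for paths in the curve graph. Theorem B follows by iteration. For Theorem A we must also keep distant points apart. We do this by writing random words into commuting subgroups supported on tori, in the spirit of the labellings of Buyalo--Dranishnikov--Schroeder \cite{BDS} and the use of the local lemma by Naor--Neiman \cite{NN}.

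\section{Background and basic properties}

\subsection{Laminations}
Fix a complete hyperbolic metric of finite area on $S$, and regard measured foliations as measured geodesic laminations. All laminations are compact. A \emph{subsurface} $W$ is $S$ or a component of the complement of a geodesic multicurve, and $\xi(W)$ is the number of curves in a pants decomposition of it; thus $\xi(S)=n+1$. Let $\ML(W)$ be the space of measured laminations in $W$, including $0$. For $\xi(W)\ge1$, let $\EL(W)$ be the set of minimal laminations that fill $W$, and put $\EL=\EL(S)$.

We use the following standard facts \cite{PH}. Leaves of measured laminations are recurrent. A minimal lamination is a closed geodesic or belongs to some $\EL(Y)$. An element $\zeta\in\EL(W)$ crosses every essential arc of $W$, and any nonempty lamination in $W$ that does not cross $\zeta$ contains it. The supports of the elements of $\ML(W)$ all lie in one compact subset of $W$.

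Dehn--Thurston coordinates $(m_i,t_i)$, where $m_i\ge0$ and $(0,t)\sim(0,-t)$, identify $\ML(W)$ with $\R^{2\xi(W)}$. Taking a curve $\beta$ of $W$ as a pants curve gives a splitting
\begin{equation}\label{split}
\ML(W)=\ML(W\setminus\beta)\times\mathbb C ,
\end{equation}
in which the laminations not crossing $\beta$ are exactly the points $(\lambda,-t)=\lambda+t\beta$ with $t\ge0$. The measures on a fixed $\zeta\in\EL$ form a convex cone of dimension at most $n+1$, on which $m_i$ and $t_i$ are linear.

The curve graph $\CC=\CC(S)$ is hyperbolic \cite{MM1} and its boundary is $\EL$, where $\zeta_i\to\zeta$ if and only if every Hausdorff limit of the $\zeta_i$ contains $\zeta$ \cite{Kla,Ham1}. (Hausdorff limits are always allowed to be subsequential.) In that case, normalized measures on $\zeta_i$ accumulate only at measures on $\zeta$. Hence $\UE$ has the same topology in $\PMF$ as in $\EL$, and it is a $G_\delta$ subset of $\EL$.

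\begin{theorem}[Gabai, \cite{Gab}]\label{gabai}
The space $\EL$ is $(n-1)$-connected and locally $(n-1)$-connected, and has dimension at most $4g+p-4$. If $g=0$, it is homeomorphic to $N_n$.
\end{theorem}

\subsection{The mapping class group}
Let $\Gamma=\Mod(S)$, with a left-invariant word metric $d$. Fix a curve $c_0$ and a marking containing it. In statements about $\CC$, an element $a\in\Gamma$ stands for the curve $ac_0$. The \emph{height} of $a$ is $|a|=\dc(c_0,ac_0)$. We write $(\,\cdot\,\mid\,\cdot\,)_a$ for the Gromov product on $\CC\cup\EL$ based at $a$, omitting the subscript when the base is $c_0$, and $\delta\ge1$ for a constant in the inequality $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$. The symbol $O(1)$ denotes a bound depending only on $S$.

The subsurface distances $d_Y(a,b)$ between translates of the marking, where now $Y$ may also be an annulus, have these properties \cite{MM2}.
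\begin{itemize}
\item[(M1)] They are uniformly coarsely Lipschitz with respect to $d$.
\item[(M2)] If $Y\ne S$ and $d_Y(a,b)$ exceeds a constant depending only on $S$, then every geodesic of $\CC$ from $a$ to $b$ passes within $O(1)$ of $\partial Y$.
\item[(M3)] For each $R$ there is $\Lambda$ such that $d(a,b)>\Lambda$ implies $d_Y(a,b)>R$ for some $Y$, possibly $Y=S$.
\end{itemize}

\begin{theorem}[Hamenst\"adt, \cite{Ham2}; see also \cite{KL}]\label{stable}
Suppose $d(h_j,h_{j+1})\le L$ and $\dc(h_i,h_j)\ge |i-j|/L-L$ for all $i,j$. Then the orbit image of $(h_j)$ in $\T(S)$ is at Hausdorff distance from a Teichm\"uller geodesic bounded in terms of $L$. In particular, if the sequence is infinite, its limit in $\EL$ is cobounded.
\end{theorem}

Cobounded foliations are uniquely ergodic by Masur's criterion \cite{Mas}. The next statement is the bounded bicombing of $\Gamma$ by hierarchy paths, with the paths reparametrized linearly.

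\begin{theorem}[Durham--Minsky--Sisto, \cite{DMS}]\label{comb}
There are a constant $C$ and maps $\gamma_{ab}\colon[0,1]\to\Gamma$, running from $a$ to $b$, such that
\[
d\big(\gamma_{ab}(s),\gamma_{a'b'}(s')\big)\le C\big(d(a,a')+d(b,b')+|s-s'|\,d(a,b)+1\big),
\]
and such that the image of $\gamma_{ab}$ in $\CC$ lies within $C$ of a geodesic from $a$ to $b$.
\end{theorem}

Simplicial complexes are locally finite, have totally ordered vertices, and carry the $\ell^1$ metric $\|x-y\|$ on barycentric coordinates. The \emph{carrier} of a point is the smallest simplex containing it. Two points at distance $\eta<2$ are both within $\eta$ of a point in the intersection of their carriers, so estimates for nearby points can be checked one simplex at a time. A \emph{$B$-step map} on $K$ is a map from the vertices of $K$ to $\Gamma$ sending adjacent vertices to elements at distance at most $B$.

\begin{lemma}[Extension]\label{extend}
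Let $\dim K\le n$. Every map $\varphi$ from the vertices of $K$ to $\Gamma$ extends to $\psi\colon K\to\Gamma$ as follows.
\begin{enumerate}
\item In $\CC$, the image of each simplex lies within $O(1)$ of the geodesics joining the images of its vertices.
\item For each $B$ there is $M=M(B)$ such that, on any subcomplex where $\varphi$ is a $B$-step map, simplices have images of diameter at most $M$, and $\|x-y\|\le1/M$ implies $d(\psi x,\psi y)=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Induct on skeleta. Write a point of a simplex as $x=(1-s)y+sv$, where $v$ is the last vertex and $y$ lies in the opposite face, and put $\psi(x)=\gamma_{\psi(y)\varphi(v)}(s)$. Hyperbolicity gives (1). In (2), induction gives a bound $d(\psi y,\varphi v)\le M'$, and so a bound on diameters. Points with $1-s\le 1/M'$ are sent within $2C$ of $\varphi(v)$. Away from $v$, the pair $(y,s)$ is a uniformly continuous function of $x$, and we apply the inductive hypothesis and Theorem~\ref{comb}.
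\end{proof}

\begin{lemma}[Ascending sequences]\label{ascend}
If $|h_{j+1}|\ge|h_j|+\delta$ and $(h_j|h_{j+1})\ge|h_j|-c$ for all $j$, then $(h_j|h_i)\ge|h_j|-c-\delta$ for all $i\ge j$.
\end{lemma}

\begin{proof}
Induct on $i-j$, using $(h_j|h_i)\ge\min\{(h_j|h_{j+1}),(h_{j+1}|h_i)\}-\delta$.
\end{proof}

\section{Going around zero sets}\label{sec:around}

In this section we deform families of measured laminations until they fill, while remembering some of their leaves.

\subsection{Tests}
Let $\Omega$ be an open $\pi_1(S)$-invariant set of geodesics in $\HH^2$. A lamination \emph{passes} $\Omega$ if one of its lifted leaves lies in $\Omega$. This is an open condition, both on $\ML(W)$ and in the Hausdorff topology. We call $\Omega$ a \emph{test} if it has the following property: whenever a boundary curve of a subsurface $W$ passes $\Omega$, so does every element of $\EL(W)$. We need two kinds of tests.

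A \emph{box} $Q$ is the set of geodesics joining two open intervals of $\partial\HH^2$ with disjoint closures. Let $\Omega(Q)$ be the set of geodesics that have three distinct $\pi_1(S)$-translates in $Q$. By recurrence, an element of $\EL(W)$ with a leaf in $Q$ passes $\Omega(Q)$.

Next, let $a$ be an essential simple arc in a subsurface $Y$, with endpoints free to slide on the boundary. A lift of $a$ joins two lifts of boundary curves; let $Q_a$ be the box of geodesics crossing both. Define
\[
\Omega(Y,a)=\pi_1(S)\,Q_a\ \cup\ \bigcup_b\Omega(Q_b),
\]
where $b$ ranges over the arcs of $Y$ that can be isotoped off $a$, including $a$ itself.

\begin{lemma}\label{tests}
\begin{enumerate}
\item The sets $\Omega(Q)$ and $\Omega(Y,a)$ are tests.
\item If a measured lamination $\lambda$ crosses a measured lamination $\mu$, then $\lambda$ passes some $\Omega(Q)$ such that every geodesic in $\overline Q$ crosses a lifted leaf of $\mu$.
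\item If laminations $\lambda_j$ all pass $\Omega(Y,a)$ and converge to a lamination $\lambda_\infty$ without closed leaves, then $\lambda_\infty$ contains no element of $\EL(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\beta$ be a boundary curve of $W$, and let $\zeta\in\EL(W)$. Suppose that $\beta$ has three lifts $\beta_1,\beta_2,\beta_3$ in $Q$, with $\beta_2$ in the middle. Some lift $\widetilde W$ has $\beta_2$ on its boundary, say on the side of $\beta_1$. Another boundary geodesic $e$ of $\widetilde W$ either equals $\beta_1$ or separates it from $\widetilde W$. Since $\zeta$ crosses every essential arc, it has a leaf separating $e$ from $\beta_2$. That leaf lies between $\beta_1$ and $\beta_2$, hence in $Q$. So $\Omega(Q)$ is a test.

For $\Omega(Y,a)$, it remains to treat the case that $\beta$ has a lift in $Q_a$. Then $\partial Y$ crosses $\beta$, so it contains an essential arc of $W$ and crosses $\zeta$. Thus $\zeta$ contains an essential arc $b$ of $Y$. This arc is disjoint from $\beta$, which contains a copy of $a$, and $\zeta$ passes $\Omega(Q_b)$.

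(2) If a leaf of $\mu$ crosses a leaf of $\lambda$, then by recurrence one lift of the first crosses three lifts of the second. Choose an interval around their three endpoints on each side.

(3) Suppose $\lambda_\infty\supset\zeta\in\EL(Y)$. Each $\lambda_j$ contains an arc $b_j$ of $Y$ that can be isotoped off $a$. The lengths of the $b_j$ tend to infinity, since otherwise $\lambda_\infty$ would contain an essential arc of $Y$ and cross $\zeta$. Their middle parts therefore accumulate on a leaf of $\lambda_\infty$ contained in $\overline Y$, and the closure of this leaf contains $\zeta$. Some lifted leaf of $\zeta$ separates the two boundary geodesics defining $Q_a$, and along a subsequence, lifts of the $b_j$ converge to this leaf. These arcs eventually cross $a$ essentially, a contradiction.
\end{proof}

\subsection{Deforming a family}
Let $P$ be a compact polyhedron. A \emph{requirement} is a pair $(A,\Omega)$, where $A\subset P$ is closed and $\Omega$ is a test. A map $f\colon P\to\ML(W)$ \emph{satisfies} it if $f(x)$ passes $\Omega$ for all $x\in A$. Finitely many requirements survive any sufficiently small perturbation of $f$.

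\begin{proposition}\label{deform}
Suppose $\xi(W)\ge1$, $\dim P<\xi(W)$, and $f_0\colon P\to\ML(W)$ is continuous and satisfies a finite set $\RQ$ of requirements. Then there are maps $f_j$, each homotopic to $f_0$ through maps satisfying $\RQ$, and a function $F\colon P\to\EL(W)$, such that whenever $x_j\to x$, every Hausdorff limit of the supports of $f_j(x_j)$ contains $F(x)$.
\end{proposition}

By compactness of $P$, the conclusion implies:
\begin{equation}\label{allpass}
\text{if every element of $\EL(W)$ passes $\Omega$, then $f_j$ satisfies $(P,\Omega)$ for large $j$.}
\end{equation}

\begin{proof}
We induct on $\xi(W)$, working in linear coordinates on $\ML(W)$. Observe first that homotopies satisfying requirements extend from closed subsets. Indeed, suppose $f(x)+D(x,s)$ is such a homotopy for $x$ in a closed set $L$. Extend $D$ continuously to $P\times[0,1]$ with $D(\cdot,0)=0$, and use
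\begin{equation}\label{hep}
f(x)+D\big(x,s\,\theta(x)\big),
\end{equation}
where the cutoff $\theta\colon P\to[0,1]$ equals $1$ on $L$ and is supported close enough to $L$.

\medskip
\noindent\emph{Step 1: one curve.} Let $f$ satisfy a finite set of requirements, and let $\beta$ be a curve in $W$. We claim that $f$ can be homotoped, keeping the requirements, so that every $f(x)$ crosses $\beta$.

Write $f=(\lambda,z)$ as in \eqref{split}. After a perturbation, $z$ is piecewise linear and has nonzero imaginary part at every vertex. Then $L=z^{-1}((-\infty,0])$ is a polyhedron of dimension at most $\xi(W)-2$. If $L$ is empty we are done; this covers the case $\xi(W)=1$.

Otherwise let $W_1,W_2$ be the components of $W\setminus\beta$, with complexities $\xi_1\ge\xi_2$; if $\beta$ does not separate, take $W_2$ empty and $\xi_2=0$. Then $\dim L<\xi_1+\xi_2$, and on $L$ we have
\[
f=\lambda_1+\lambda_2+t\beta,\qquad \lambda_i\in\ML(W_i),\quad t\ge0 .
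\]
For each requirement $(A,\Omega)$, write $A\cap L$ as a union of three closed sets, on each of which a fixed one of the three summands passes $\Omega$. This gives requirements on $\lambda_1$ and on $\lambda_2$. Triangulate $L$ finely, and enlarge their closed sets to subcomplexes.

Let $L_1$ be the $(\xi_1-1)$-skeleton of $L$. Let $L_2$ be the subcomplex of the barycentric subdivision spanned by the barycenters of the other simplices. Then $\dim L_i<\xi_i$, and $L_2$ is empty if $\xi_2=0$. Call one of the given tests \emph{relevant} if $\beta$ passes it. Every element of $\EL(W_i)$ passes the relevant tests. By induction, \eqref{allpass} and \eqref{hep}, we can homotope $\lambda_i$ on $L$, keeping its requirements, until it passes all relevant tests on $L_i$.

Each simplex of the barycentric subdivision is the join of its faces in $L_1$ and $L_2$. Let $H_i$ be the set where the join coordinate of $L_i$ is at least $1/2$. Sliding along join lines gives a homotopy of the identity of $L$ that preserves simplices and ends by taking $H_i$ into $L_i$. Precompose $\lambda_i$ with it. Since $L=H_1\cup H_2$, the lamination $\lambda_1+\lambda_2$ now passes all relevant tests at every point of $L$.

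So far $t$ has not changed, and $f|_L$ has kept its requirements. These no longer depend on the summand $t\beta$. We may therefore increase $z=-t$ to $0$, and then to a small positive number.

Finally, extend this whole homotopy from $L$ to $P$ by \eqref{hep}, choosing the $\mathbb C$-component of $D$ to be real and nonnegative. Points outside $L$ never enter $(-\infty,0]$, and points of $L$ have left it. This proves the claim.

\medskip
\noindent\emph{Step 2: all curves.} Enumerate the curves $\alpha_j$ of $W$, the proper subsurfaces $Y_j$ of $W$, and a basis of boxes $Q_j$. At stage $j$, apply Step 1 to $f_{j-1}$ and $\alpha_j$, keeping all requirements imposed so far, and call the result $f_j$. For each $x\in P$, record the following tests passed by $f_j(x)$:
\begin{itemize}
\item[(a)] a test from Lemma~\ref{tests}(2), with $\mu=\alpha_j$;
\item[(b)] a test $\Omega(Y_i,a)$, for each $i\le j$ such that $f_j(x)$ crosses $\partial Y_i$;
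\item[(c)] all those among $\Omega(Q_1),\dots,\Omega(Q_j)$ that it passes.
\end{itemize}
These tests are passed on a closed ball about $x$ of radius less than $1/j$. Cover $P$ by the interiors of finitely many such balls, and impose the corresponding requirements from now on.

Suppose $x_j\to x$, and let $\lambda_\infty$ be a Hausdorff limit of the supports of $f_j(x_j)$. By (a), it crosses every curve of $W$, so it has no closed leaves. Also by (a), for each $i$ the maps $f_j$ eventually cross $\partial Y_i$ at every point. So (b) and Lemma~\ref{tests}(3) show that $\lambda_\infty$ contains no element of $\EL(Y_i)$. Hence it contains an element of $\EL(W)$.

Apply this with $x_j$ the center of a ball from stage $j$ whose interior contains $x$, and call the resulting element $F(x)$. If a basis box $Q$ contains a leaf of $F(x)$, then $f_j(x_j)$ passes $\Omega(Q)$ for infinitely many $j$. By (c), this test is eventually required on a neighborhood of $x$. So for \emph{every} sequence tending to $x$, every Hausdorff limit has a leaf in $\overline Q$. Letting $Q$ shrink to a leaf of $F(x)$, we see that the limit contains $F(x)$.
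\end{proof}

When $W=S$, the function $F$ is continuous. Indeed, if $x_i\to x$, choose $j_i\to\infty$ so that $F(x_i)$ lies within $1/i$ of the support of $f_{j_i}(x_i)$. Any Hausdorff limit of the $F(x_i)$ then lies in a lamination containing $F(x)$, so it contains $F(x)$. Moreover,
\begin{equation}\label{limit}
\text{if $(A,\Omega(Q))\in\RQ$ and $x\in A$, then some geodesic in $\overline Q$ does not cross the lift of $F(x)$,}
\end{equation}
because a Hausdorff limit of the $f_j(x)$ contains $F(x)$ and has a leaf in $\overline Q$.

\subsection{Avoiding a point}

\begin{proposition}\label{avoid}
For every $\omega\in\EL$, the space $\EL\setminus\{\omega\}$ is $(n-1)$-connected.
\end{proposition}

\begin{proof}
It suffices to approximate any map $F_0$ from a disc $P$ of dimension at most $n$ to $\EL$ by maps that miss $\omega$. For then a sphere in $\EL\setminus\{\omega\}$ of dimension less than $n$ bounds a disc in $\EL$ by Theorem~\ref{gabai}. The boundary of a close approximation to that disc is joined to the sphere by a small homotopy, by local $(n-1)$-connectivity.

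Given $\zeta_0\in\EL$ and a neighborhood $V$ of it, every small enough box $Q$ around a leaf of $\zeta_0$ has this property: each $\zeta\in\EL$ that fails to cross some geodesic of $\overline Q$ lies in $V$. To see this, note that a Hausdorff limit of such $\zeta$, as $Q$ shrinks, does not cross $\zeta_0$, and so contains it. We can therefore choose finitely many requirements $(A_i,\Omega(Q_i))$, passed by $F_0$, so that any $F$ obeying \eqref{limit} for them is as close to $F_0$ as we wish.

Triangulate $P$, send each vertex $v$ to a measure of norm one on $F_0(v)$, and extend affinely in the coordinates $(m_i,t_i)$ to a map $f_0\colon P\to\ML(S)$. Along simplices of finer and finer triangulations shrinking to a point $x$, the values at the vertices accumulate at measures on $F_0(x)$, and so do their convex combinations. Hence $f_0$ satisfies the requirements if the triangulation is fine enough.

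The cone of measures on $\omega$ has dimension at most $n+1$, and $n+(n+1)<\dim\ML(S)$. After a small translation, $f_0$ misses this cone, so every $f_0(x)$ crosses $\omega$. Add finitely many requirements from Lemma~\ref{tests}(2), with $\mu$ a measure on $\omega$, whose closed sets cover $P$. By \eqref{limit}, the map $F$ given by Proposition~\ref{deform} is close to $F_0$ and misses $\omega$.
\end{proof}

\section{Pushing outward}

Given a complex in $\Gamma$, we first choose directions that point away from the basepoint. Up to translation, finitely many choices are enough.

\begin{lemma}[Finite lists]\label{lists}
For each $B$ there are $\kappa_1$ and a finite list of continuous maps from standard simplices to $\EL$, with the following property. If $\varphi$ is a $B$-step map on $K$ and $\dim K\le n$, then there is a continuous $F\colon K\to\EL$ such that, for each simplex $\sigma$ and vertex $v\in\sigma$, the map $\varphi(v)^{-1}F|_\sigma$ is on the list, and
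\[
(c_0\,|\,F(x))_{\varphi(v)}\le\kappa_1\qquad\text{for all }x\in\sigma .
\]
\end{lemma}

\begin{proof}
Induct on skeleta. It suffices to treat the first vertex $v$ of $\sigma$, since the other vertices have images within $B$ of $\varphi(v)$. Translate by $\varphi(v)^{-1}$, and put $c=\varphi(v)^{-1}c_0$. By induction, the boundary map $\Sigma\colon\partial\sigma\to\EL$ is one of finitely many, and $(c\,|\,\Sigma(x))\le\kappa'$ on $\partial\sigma$ for a uniform $\kappa'$. (For a vertex, $\Sigma$ is empty.)

Fix $\Sigma$. By Proposition~\ref{avoid}, each point outside its image is missed by some extension of $\Sigma$ to $\sigma$. Since $\EL$ is second countable, there are extensions $F_1,F_2,\dots$ such that each such point is missed by one of them. We claim that there is $m$ such that, for each curve $c$ with $(c\,|\,\Sigma(\cdot))\le\kappa'$, some $j\le m$ has $(c\,|\,F_j(\cdot))\le m$ throughout $\sigma$. This will complete the induction.

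If not, there are such curves $c_m$ for which each of $F_1,\dots,F_m$ takes a value having Gromov product greater than $m$ with $c_m$. The image of $F_1$ is compact, so a subsequence of $(c_m)$ converges to a point $\omega\in\EL$. This point lies in the image of every $F_j$, but not in the image of $\Sigma$, a contradiction.
\end{proof}

We now move a definite distance in these directions. The essential point is that $C_0$ does not depend on $B$, so the lemma can be applied to its own output.

\begin{lemd}[Pushing outward]
There is $C_0=C_0(S)$ such that for each $B$ there is $\kappa$, and for each $B$ and $D$ there is $M$, with the following property. Let $\varphi$ be a $B$-step map on $K$, with $\dim K\le n$, and let $t$ be a real function on the vertices with $\kappa\le t(v)-|\varphi(v)|\le D$. Then there is $\psi\colon K\to\Gamma$ such that, for each point $x$ and vertex $v$ of a simplex $\sigma$,
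\begin{enumerate}
\item $d(\psi(x),\varphi(v))\le M$;
\item $\min_\sigma t-C_0\le|\psi(x)|\le\max_\sigma t+C_0$;
\item $(\psi(x)\,|\,\varphi(v))\ge|\varphi(v)|-\kappa$;
\item $d(\psi(x),\psi(y))\le C_0$ for all $y\in K$ with $\|x-y\|\le1/M$.
\end{enumerate}
\end{lemd}

\begin{proof}
Take $F$ from Lemma~\ref{lists}. By a ray in $\CC$ we mean a $(1,O(1))$-quasigeodesic ray. For $x,v\in\sigma$, a ray from $c_0$ to $F(x)$ passes within $\kappa_1+O(1)$ of $\varphi(v)$. For $x,y\in\sigma$ we also have
\[
(F(x)|F(y))\ge|\varphi(v)|+(F(x)|F(y))_{\varphi(v)}-2\kappa_1-O(1).
\]
The list is finite, so after a number of barycentric subdivisions depending only on $B$ and $D$, we obtain a complex $K'$ such that
\begin{equation}\label{fellow}
(F(x)|F(y))\ge\max\nolimits_\sigma t\quad\text{whenever $x,y$ lie in one simplex of $K'$ contained in $\sigma$.}
\end{equation}

Let $w$ be a vertex of $K'$, and let $v$ be the first vertex of its carrier in $K$. Consider the point at height $t(v)$ on a ray from $c_0$ to $F(w)$. If $\kappa$ is large compared with $\kappa_1$, this point is within $O(1)$ of any ray from $\varphi(v)$ to $F(w)$, at distance at most $D+2\kappa_1+O(1)$ from $\varphi(v)$. There are only finitely many possibilities for $\varphi(v)^{-1}F(w)$; fix a ray from $c_0$ to each. We can thus choose $\psi(w)\in\Gamma$ within $O(1)$ of our point in $\CC$, with $\varphi(v)^{-1}\psi(w)$ in a finite set depending only on $B$ and $D$.

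Now $\psi$ is a $B'$-step map on $K'$, where $B'$ depends only on $B$ and $D$. Extend it by Lemma~\ref{extend}. This gives (1) and (4). By \eqref{fellow} and Lemma~\ref{extend}(1), the point $\psi(x)$ lies within $O(1)$ of the part of a ray from $c_0$ to $F(x)$ between heights $\min_\sigma t$ and $\max_\sigma t$. This gives (2). It also gives (3), once $\kappa$ is large in terms of $\kappa_1$ and $B$.
\end{proof}

We take $C_0$ large enough to serve as the $O(1)$ in Lemma~\ref{extend}(2) as well.

\section{The set of hyperbolic points}

\begin{proposition}\label{dense}
Let $P$ be a compact polyhedron of dimension at most $n$, and let $P_0$ be a subpolyhedron. Every continuous $F\colon P\to\EL$ can be uniformly approximated by continuous maps $F'$ that agree with $F$ on $P_0$ and send $P\setminus P_0$ into $\COB$.
\end{proposition}

\begin{proof}
Let $\rho$ be a continuous function on $P\setminus P_0$ that is large everywhere and tends to infinity at $P_0$. Triangulate $P\setminus P_0$ so finely that on each simplex $\sigma$ the values of $F$ have mutual Gromov products at least $\max_\sigma\rho$. Send each vertex $v$ to an element of $\Gamma$ whose product with $F(v)$ is at least $\max_\sigma\rho$ for all $\sigma\ni v$. Extend by Lemma~\ref{extend}, and pass to a fine subdivision $K_0$. We obtain a $C_0$-step map $\varphi_0$ on $K_0$ with
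\[
(\varphi_0(v)\,|\,F(x))\ge\rho(x)-O(1)\quad\text{whenever $v$ and $x$ lie in one simplex of $K_0$.}
\]

Given a $C_0$-step map $\varphi_j$ on $K_j$, apply Lemma D with $t=|\varphi_j|+D$, for a fixed large $D$ depending only on $S$. Let $K_{j+1}$ be a subdivision of $K_j$ with mesh at most $1/M$, and let $\varphi_{j+1}$ be the restriction of $\psi$ to its vertices. This is again a $C_0$-step map.

For $x\in P\setminus P_0$, let $h_j=\varphi_j(v_j)$, where $v_j$ is a vertex of the carrier of $x$ in $K_j$. By Lemma D,
\[
d(h_j,h_{j+1})\le M,\qquad |h_{j+1}|\ge|h_j|+\delta,\qquad (h_j|h_{j+1})\ge|h_j|-\kappa .
\]
By Theorem~\ref{stable}, the sequence converges to a cobounded lamination $F'(x)$, which does not depend on the choice of the $v_j$. By Lemma~\ref{ascend}, we have $(h_j|F'(x))\ge|h_j|-O(1)$.

For each $j$, the same $v_j$ may be used at all points near $x$, so $F'$ is continuous. The case $j=0$ gives $(F(x)|F'(x))\ge\rho(x)-O(1)$. Hence $F'$ is close to $F$ and extends continuously by $F$ on $P_0$.
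\end{proof}

\begin{proof}[Proof of Theorem B]
Let $X$ be any set with $\COB\subset X\subset\EL$. By Theorem~\ref{gabai}, a sphere in $X$ of dimension less than $n$ bounds a disc in $\EL$, and the disc can be taken in any prescribed neighborhood of a point if the sphere is close enough to that point. Proposition~\ref{dense} moves the interior of the disc into $X$ by an arbitrarily small amount.
\end{proof}

\begin{proof}[Proof of Corollary C]
We use the characterization of N\"obeling spaces \cite{Nag}, in the form applied in \cite{HP,Gab}. A Polish space of dimension at most $n$ is homeomorphic to $N_n$ if it is $(n-1)$-connected, locally $(n-1)$-connected, and has the \emph{locally finite $n$-discs property}. This means that for each open cover $\mathcal U$, every sequence of maps of the $n$-disc is $\mathcal U$-close to a sequence whose images form a locally finite family. Open subsets of $N_n$ have this property.

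As a $G_\delta$ subset of $\EL\cong N_n$, the space $\UE$ is Polish of dimension at most $n$. By Theorem B, only the last property remains. Given a cover $\mathcal U$ and discs in $\UE$, extend the members of $\mathcal U$ to open subsets of $\EL$, and let $O$ be their union. Make the discs locally finite in $O$. Then use Proposition~\ref{dense} to move the $i$th disc into $\UE$ by less than $1/i$, and by so little that it remains $\mathcal U$-close to the original. The new family is still locally finite in $O$, and so in $\UE$.
\end{proof}

\section{Hyperbolic groups in Teichm\"uller space}

From now on $k\ge1$ and $g\ge2k+1$; in particular $k\le n$. Repeated pushing can build a map from a hyperbolic group to $\Gamma$, but nothing so far prevents the map from folding. Before each push we will therefore move sideways, separating points in $\Gamma$ while barely moving in $\CC$.

\subsection{Labels on tori}
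A \emph{chain} is a pair of simple closed curves meeting once. Let $\Ch(S)$ be the complex whose simplices are systems of disjoint chains. Hatcher and Vogtmann \cite{HV} proved that it is $\lfloor(g-3)/2\rfloor$-connected, for a surface of genus $g$ with any number of boundary components. The link of a $q$-simplex is the corresponding complex for a surface of genus $g-q-1$. So $\Ch(S)$ is $(k-1)$-connected, and links of $q$-simplices are $(k-q-2)$-connected.

Under these conditions, Galatius and Randal-Williams \cite[Theorem 2.4]{GRW} prove the following. A simplicial map to $\Ch(S)$ from the PL triangulated boundary of a disc of dimension at most $k$, injective on each simplex, extends to a map with the same properties on a PL triangulation of the disc.

\begin{lemma}[Labelling]\label{label}
There is $C_1=C_1(S)$ such that, for all $\Lambda,E,s$, the following holds for every sufficiently large integer $\ell$. Let $\varphi$ be a $C_0$-step map on a finite complex $K$ of dimension at most $k$. Let $\mathcal P$ be a set of pairs of disjoint simplices, such that each vertex is involved in at most $E\ell^s$ pairs. Then there is $\chi\colon K\to\Gamma$ such that
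\begin{enumerate}
\item $\dc(\chi(x),\varphi(v))\le C_1$ and $d(\chi(x),\varphi(v))\le C_1\ell$ when $x$ and $v$ lie in one simplex;
\item $d(\chi(x),\chi(y))\le C_1$ when $\|x-y\|\le1/(C_1\ell)$;
\item $d(\chi(x),\chi(y))>\Lambda$ when $x\in\sigma$, $y\in\tau$ and $\{\sigma,\tau\}\in\mathcal P$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct a subdivision $K'$ of $K$ and a simplicial map $K'\to\Ch(S)$ that is injective on simplices. Send each vertex $v$ of $K$ to the $\varphi(v)$-translate of a fixed chain, and extend over the skeleta by the result just quoted. After translating by $\varphi(v)^{-1}$, where $v$ is the first vertex of a simplex, only finitely many boundary problems arise in each dimension. Fix one solution for each. Thus the subdivision of each simplex, together with its translated map, comes from a finite list depending only on $S$.

Let $(\alpha_u,\beta_u)$ be the chain assigned to a vertex $u$ of $K'$. Independently for each $u$, choose uniformly at random a positive word $w_u$ of length $\ell$ in the two Dehn twists $T_{\alpha_u}$ and $T_{\beta_u}^{-1}$. The $2^\ell$ words give distinct mapping classes, because on the homology of the torus around the chain these twists act by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, which generate a free semigroup. For $0\le r\le1$, let $w_u[r]$ be the prefix of length $\lfloor\ell\min\{1,(k+1)r\}\rfloor$. If $x$ has barycentric coordinates $x_u$ in $K'$, and $v(x)$ is the first vertex of its carrier in $K$, put
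\[
\chi(x)=\Big(\prod_u w_u[x_u]\Big)\,\varphi(v(x)).
\]
The nontrivial factors of the product are supported on disjoint tori, so they commute.

The product fixes the boundary of each of these tori. Those curves are within $O(1)$ of $\varphi(v(x))$ in $\CC$, which proves the first half of (1). Lengthening one prefix by a letter $T$ multiplies $\chi(x)$ on the right by $\varphi(v(x))^{-1}T\varphi(v(x))$, which lies in a fixed finite set. Replacing $v(x)$ by an adjacent vertex moves $\chi(x)$ by at most $C_0$. So on each simplex of $K'$ we have $d(\chi x,\chi y)\le O(1)(\ell\|x-y\|+1)$. This gives the rest of (1) and (2), whatever the words are.

Call a pair $\{\sigma,\tau\}\in\mathcal P$ \emph{bad} if it violates (3). The formula for $\chi(x)$ depends on $x\in\sigma$ only through $v(x)$ and the prefix lengths, for which there are $O(1)(\ell+1)^{k+1}$ possibilities; likewise for $y\in\tau$. Fix one possibility for each. Some $u$ has $x_u\ge1/(k+1)$, so the whole word $w_u$ occurs in $\chi(x)$. It does not occur in $\chi(y)$, because $\sigma$ and $\tau$ are disjoint. Given all the other words, $\chi(x)$ is an injective function of $w_u$. Hence the probability that the pair is bad is at most
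\[
O(1)\,(\ell+1)^{2k+2}\,V(\Lambda)\,2^{-\ell},
\]
where $V(\Lambda)$ is the size of a ball of radius $\Lambda$ in $\Gamma$. This event is independent of the collection of events for pairs sharing no vertex with $\sigma\cup\tau$, which is all but at most $(2k+2)E\ell^s$ of them. For large $\ell$, the Lov\'asz local lemma \cite{ErL} gives a choice of words with no bad pair.
\end{proof}

\subsection{The embedding}
Let $G$ be an infinite hyperbolic group with $\dim\partial G\le k$, and let $Z=\partial G$ carry a visual metric $d_Z$. This metric is doubling \cite{BS}. By Buyalo and Lebedeva \cite{BL}, at every scale $r$ it has an open cover with multiplicity at most $k+1$, mesh at most $r/2$, and Lebesgue number at least a fixed multiple of $r$. Keep just one member around each point of a net at a fixed small multiple of that scale, and let $K(r)$ be the nerve. There are then constants $E_0\ge1$ and $s$, depending only on $Z$, such that
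\begin{itemize}
\item the usual partition of unity $p_r\colon Z\to K(r)$ is $(E_0/r)$-Lipschitz;
\item for $N\ge1$, at most $E_0N^s$ simplices have a vertex that meets a given ball of radius $Nr$.
\end{itemize}
Choose a point $z_U$ in each member $U$ of each cover.

\begin{proof}[Proof of Theorem A]
We choose constants in the following order. Take $C_0$ and $C_1$ as above, and $\kappa$ from Lemma D with $B=C_1$. Let $H$ be large in terms of these. Take $M$ from Lemma D with $B=C_1$ and $D=H+C_0+C_1$. Let $\Lambda$ be large in terms of $H$ and $M$. Finally let $\ell$ be large, and put
\[
N=E_0^2C_1M\ell,\qquad r_j=N^{-j}\operatorname{diam}Z .
\]
Since $N$ is only linear in $\ell$, each vertex of $K(r)$ will be involved in at most $E\ell^s$ of the pairs used below, with $E$ independent of $\ell$. So a large enough $\ell$ is admissible in Lemma~\ref{label}. Below, $O(1)$ is independent of $H$ and of all later choices.

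\medskip
\noindent\emph{Construction.} We build maps $\Phi_j\colon Z\to\Gamma$, starting with $\Phi_0\equiv1$, such that
\begin{equation}\label{ind}
\big||\Phi_jz|-jH\big|\le C_0,\qquad\text{and}\qquad d_Z(z,z')\le r_j\ \Longrightarrow\ d(\Phi_jz,\Phi_jz')\le C_0 .
\end{equation}
Given $\Phi_j$, the assignment $U\mapsto\Phi_j(z_U)$ is a $C_0$-step map on $K(r_j)$. Let $\mathcal P$ consist of the pairs of carriers of $p_{r_j}(z)$ and $p_{r_j}(z')$, for
\begin{equation}\label{pair}
r_j<d_Z(z,z')\le Nr_j .
\end{equation}
Such carriers are disjoint. Apply Lemma~\ref{label}, and put $X_j=\chi\circ p_{r_j}$. The values of $X_j$ have height within $C_0+C_1$ of $jH$.

Let $r'=r_j/(E_0C_1\ell)$. Then $U\mapsto X_j(z_U)$ is a $C_1$-step map on $K(r')$. Apply Lemma D with the constant function $t=(j+1)H$, and put $\Phi_{j+1}=\psi\circ p_{r'}$. Since $r_{j+1}=r'/(E_0M)$, condition \eqref{ind} holds for $j+1$. We also have
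\begin{equation}\label{steps}
d(X_jz,\Phi_{j+1}z)\le M+C_1,\qquad d(\Phi_jz,\Phi_{j+1}z)\le C_0+C_1\ell+C_1+M .
\end{equation}
By Lemma~\ref{label}(1) and Lemma D(3), $(\Phi_jz|\Phi_{j+1}z)\ge jH-O(1)$. So Lemma~\ref{ascend} gives
\begin{equation}\label{tracks}
(\Phi_jz\,|\,\Phi_iz)\ge jH-O(1)\qquad\text{for all }i\ge j .
\end{equation}

\medskip
\noindent\emph{Separation.} Suppose $z,z'$ satisfy \eqref{pair}. Write $a,a'$ for their images under $X_j$, and $b,b'$ for their images under $\Phi_{j+1}$. We claim that
\[
(b|b')\le jH+O(1).
\]
We know that $d(a,a')>\Lambda$. By (M3), (M1) and \eqref{steps}, the choice of $\Lambda$ gives a $Y$ for which both $d_Y(a,a')$ and $d_Y(b,b')$ exceed $2H+2C_0$ and the constant in (M2). If $Y=S$, the claim follows from \eqref{ind}. Otherwise geodesics $[a,a']$ and $[b,b']$ in $\CC$ both pass within $O(1)$ of $\partial Y$. All points of the first have height at most $jH+O(1)$. So some point of the second does too, which proves the claim.

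Now let $i,i'\ge j+1$. By \eqref{tracks}, the products $(b|\Phi_iz)$ and $(b'|\Phi_{i'}z')$ are at least $(j+1)H-O(1)$. Since $H$ is large, hyperbolicity and the claim give $(\Phi_iz|\Phi_{i'}z')\le jH+O(1)$. Therefore
\begin{equation}\label{apart}
\dc(\Phi_iz,\Phi_{i'}z')\ge H(i+i'-2j)-O(1).
\end{equation}

\medskip
\noindent\emph{Conclusion.} For $z,z'\in Z$, let $m\le\infty$ be the largest index with $d_Z(z,z')\le r_m$, and set
\[
\Delta\big((z,i),(z',i')\big)=i+i'-2\min\{i,i',m\}.
\]
Sending $(z,i)$ to a point on a ray to $z$, at distance proportional to $i$ from the identity, gives a quasi-isometry from $(Z\times\mathbb N,\Delta)$ to $G$; see \cite{BS}. So it suffices to study the map $(z,i)\mapsto\Phi_i(z)$.

Descending from both points to level $\min\{i,i',m\}$, and using \eqref{steps} and \eqref{ind}, bounds $d(\Phi_iz,\Phi_{i'}z')$ above by a linear function of $\Delta$. We also have $\dc(\Phi_iz,\Phi_{i'}z')\ge H\Delta-2H-O(1)$. If $\min\{i,i'\}\le m+1$, then $\Delta\le|i-i'|+2$, and this follows by comparing heights. Otherwise it follows from \eqref{apart} with $j=m+1$.

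The orbit map $\Gamma\to\T(S)$ and the systole map $\T(S)\to\CC$ are coarsely Lipschitz. So we have quasi-isometric embeddings of $G$ in all three spaces. The image in $\T(S)$ lies in an orbit, so it is thick. Theorem~\ref{stable}, applied to the images of geodesics of $G$, shows that it is quasiconvex and that the induced embedding $\partial G\to\EL$ takes values in $\COB$. These points are uniquely ergodic, so they are also the limit points in $\PMF$ \cite{Kla}, and they are hyperbolic by \cite{DF}.
\end{proof}

\section{Future questions in Teichm\"uller geometry}

Lemma D works in all dimensions up to $n$. The stronger restriction in Theorem A comes only from the labels, which need commuting subgroups of exponential growth. Powers of Dehn twists commute in greater numbers, but they supply too few labels for our counting argument.

\begin{question}
Does $\T(S)$ contain a thick, quasiconvex, quasi-isometric copy of $\HH^{n+1}$? Does it contain one of every hyperbolic group with $\dim\partial G\le n$, or does conformal dimension become an obstruction near the top of this range?
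\end{question}

In genus zero no larger dimension is possible, by Theorem~\ref{gabai}. In general, the proof of Corollary C applies to any surface for which $\EL\cong N_n$. Our arguments do not decide the following.

\begin{question}
Is the set of hyperbolic points homeomorphic to $N_n$ in every genus?
\end{question}

\end{document}
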